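# Class numbers of binary cubic forms are Fourier coefficients of the sextic theta function

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $h(D)=\sum_R 1/|\mathrm{Aut}\,R|$, summed over the cubic rings of discriminant $D$, or equivalently over the $\mathrm{GL}_2(\mathbb Z)$-classes of integral binary cubic forms. Shintani's zeta functions [Sh] are
$$\xi^\pm(s)=2\sum_{\pm D>0}h(D)|D|^{-s}.$$
They behave like automorphic $L$-functions of degree four. The combinations $\sqrt3\,\xi^+\pm\xi^-$ have self-dual functional equations (Ohno, Nakagawa [Na]), and Hough and Lee proved subconvexity for them and for the Maass form twists [HL1, HL2]. They are not finite sums of Euler products [Th], and to my knowledge no automorphic form with these coefficients was known.

We identify such a form: it is Kubota's theta function on the sixfold cover of $\mathrm{GL}_2$.

Determining the coefficients of the $n$-fold theta function is itself an old problem. The best previous results are as follows.

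* Patterson [Pa] solved the case $n=3$.
* For $n\ge4$, Kazhdan and Patterson [KP] proved periodicity and Hecke relations. These leave the coefficients at primes undetermined, and the problem is listed as open in [FDH].
* For $n=6$, Chinta, Friedberg and Hoffstein [CFH] conjectured a formula at square indices and verified it over the rational function field. Bröker and Hoffstein [BH] tested it numerically over $\mathbb Q(\sqrt{-3})$. Friedberg and Ginzburg [FG] proved related identities for descents, which they could not identify with the theta function.

### Statements

Let $\omega=e^{2\pi i/3}$, $F=\mathbb Q(\omega)$ and $\mathbf e(z)=e^{2\pi i(z+\bar z)}$. Call $c\in\mathbb Z[\omega]$ *primary* if $c\equiv1 \pmod 3$. For primary $c$, assumed odd in the last two formulas, put
$$G(c)=\frac1{\sqrt{Nc}}\sum_{x\bmod c}\Big(\frac xc\Big)_3\mathbf e\Big(\frac xc\Big),\quad g_6(r,c)=\sum_{x\bmod c}\Big(\frac xc\Big)_6\mathbf e\Big(\frac{rx}c\Big),\quad \varepsilon(c)=\frac1{\sqrt{Nc}}\sum_{x\bmod c}\mathbf e\Big(\frac{x^2}c\Big).$$
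The number $\varepsilon(c)$ is a root of unity depending only on $c$ modulo $8$. For nonzero $r\in\mathbb Z[\omega]$ define
$$\varrho(r)=\operatorname*{Res}_{s=7/6}\ \sum_{c\text{ primary, odd}}\frac{\overline{\varepsilon(c)}\,g_6(r,c)}{Nc^{\,s}}. \tag{1}$$

These are the coefficients of a sextic theta function. Indeed, consider Kubota's Eisenstein series on hyperbolic 3-space,
$$\sum_{c\text{ primary, odd}}\ \sum_{d\in\mathbb Z[\omega]}\overline{\varepsilon(c)}\Big(\frac dc\Big)_6\Big(\frac{y}{|cz+d|^2+|c|^2y^2}\Big)^s .$$
In its residue at $s=7/6$, the coefficient of $\mathbf e(rz)$ is a fixed constant times $\varrho(r)N(r)^{1/12}\,yK_{1/6}(4\pi|r|y)$. We normalize by
$$T(r)=N(r)^{1/12}\varrho(16r)/\varrho(16).$$
The weight $\varepsilon$ and the factor $16$ only fix the local data at $2$.

Put $h^*(D)=\sum_{d^2\mid D}\mu(d)h(D/d^2)$.

**Theorem 1.** *We have $\varrho(16)=(2\pi)^{1/3}\Gamma(\tfrac13)^2/(60\sqrt3\,\zeta_F(2))$. For every nonzero integer $D\equiv0,1\pmod 4$,*
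$$T(D)=6\,h^*(D)\quad(D>0),\qquad T(D)=2\sqrt3\,h^*(D)\quad(D<0).$$

Summing over such $D$ gives
$$\xi^+(s)=\frac{\zeta(2s)}3\sum_{D>0}\frac{T(D)}{D^s},\qquad \xi^-(s)=\frac{\zeta(2s)}{\sqrt3}\sum_{D<0}\frac{T(D)}{|D|^s}.$$
So Shintani's zeta functions are Asai series [As] of the sextic theta function.

If $D$ is the discriminant of a quadratic field, then $h^*(D)=\frac12|\mathrm{Cl}(D)[3]|$. Theorem 1 is then an analytic class number formula for 3-torsion:
$$|\mathrm{Cl}(D)[3]|=T(D)/3\quad(D>0),\qquad |\mathrm{Cl}(D)[3]|=T(D)/\sqrt3\quad(D<0).$$
In particular, the conjecture $|\mathrm{Cl}(D)[3]|\ll|D|^\epsilon$ is exactly the Ramanujan-type bound for $T$ at these indices.

For general indices, define $h_F$ and $h_F^*$ in the same way, using cubic rings over $\mathbb Z[\omega]$. Their discriminants are defined up to powers of $\omega$.

**Theorem 2.** *If $0\ne\Delta\in\mathbb Z[\omega]$ is divisible by $27$ and is a square modulo $4$, then*
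$$\sum_{i=0}^2|T(-3\omega^i\Delta)|^2=18\,h_F^*(\Delta).$$

This covers every index, because $\varrho$ is unchanged by sixth powers of $2$ and $\sqrt{-3}$.

**Theorem 3 (the Chinta–Friedberg–Hoffstein identity over $\mathbb Q(\omega)$).** *With all variables primary,*
$$\sum_m\frac{T(m^2)}{Nm^{u}}=\sum_d\frac1{Nd^{\,3u-1/2}}\ \Big(\sum_n\frac{\overline{G(n)}}{Nn^u}\Big)^2 .$$
*In particular $T(\pi^2)=2\overline{G(\pi)}$ for every primary prime $\pi$.*

**Method.** We restrict the *cubic* theta function of $\mathbb Q(\omega,\sqrt D)$ to $\mathrm{SL}_2$ over two quadratic subfields. Over $\mathbb Q(\omega)$, its coefficients become sextic Gauss sums, and its constant term produces $\varrho$. Over $\mathbb Q(\sqrt D)$, the cover splits and the Gauss sums disappear, and the same constant term becomes a sum over cubic class characters. Restriction to a subfield is Asai's idea, and the regularization follows Zagier [Za].

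## 2. Notation and quoted results

An *$\omega$-algebra* $E$ is a finite product of number fields containing $\mathbb Q(\omega)$. In each factor we identify $\omega$ with $e^{2\pi i/3}$.

Fix a finite set $S\supset\{\infty,2,3\}$ of places of $\mathbb Q$. We take it so large that every field used is unramified outside $S$ and has a principal ring of $S$-integers, and that the index $r$ under study is an $S$-unit.

For an étale $\mathbb Q$-algebra $k$ we use the following notation.

* $O_k$ is the ring of $S$-integers.
* $k_S=k_\infty\times k_f$ is the product of the completions above $S$, and $|\cdot|_k$ is its module.
* $\psi$ is the standard adelic character composed with the trace. Measures are self-dual, so $k_S/O_k$ has volume $1$.
* A superscript $S$ removes Euler factors above $S$. For a field $k$, put $\kappa_k=\operatorname{Res}_{s=1}\zeta_k^S(s)$.

The symbol $\mathbb E$ denotes an average over a finite or compact group.

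Residue symbols $(a/b)$ and Hilbert symbols are cubic unless marked. They are normalized by $(u,b)_v=(u/v)^{v(b)}$ for units $u$ at $v\nmid3$. Let $(a,b)$ be the product of the Hilbert symbols above $S$. For coprime $a,b\in O_E$, reciprocity reads
$$(a/b)=(b/a)\,(b,a). \tag{2}$$

For a place $v$ of $E$ outside $S$, with norm $q$ and uniformizer $\varpi$, define $\tau_v$ to vanish off $O_v$ and to satisfy
$$\tau_v(\xi)=1,\qquad q^{-1/2}\sum_{x\bmod v}(x/v)\psi_v(x/\xi),\qquad 0$$
for $v(\xi)=0,1,2$ respectively. Extend it by $\tau_v(\varpi^3\xi)=q^{1/2}\tau_v(\xi)$ on $O_v$.

Put $\tau=\prod_v\tau_v$, and write $G_E(c)=\tau(c)$ for squarefree $c\in O_E$. This is the normalized cubic Gauss sum. For coprime arguments, $G_E(c_1c_2)=(c_1/c_2)(c_2/c_1)G_E(c_1)G_E(c_2)$.

### The cubic theta representation

Let $E$ be a field. In the threefold cover of $\mathrm{GL}_2$, let $\mathbf n(x)$ and $\mathbf n^-(x)$ be the canonical lifts of the upper and lower unipotent matrices. Put
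$$\mathbf w=\mathbf n(-1)\mathbf n^-(1)\mathbf n(-1),\qquad \mathbf h(t)=\mathbf n(t)\mathbf n^-(-1/t)\mathbf n(t)\mathbf w.$$
Thus $\mathbf h(t)$ lifts $\mathrm{diag}(t,1/t)$. Let $\mathbf d(t^3)$ be the cube of any lift of $\mathrm{diag}(t,1)$. Steinberg's relations give
$$\mathbf h(a)\mathbf h(b)=(a,b)_v\mathbf h(ab),\quad \mathbf h(t)^{-1}\mathbf w=\mathbf w\mathbf h(t),\quad \mathbf w\mathbf n(z)=\mathbf n(-1/z)\mathbf h(1/z)\mathbf n^-(1/z). \tag{3}$$

We use the theorem of Patterson, Deligne and Kazhdan–Patterson ([De]; [KP, §§I.3–I.4, II.1–II.2], with $n=3$, $r=2$, $c=2$), written in the Kirillov model. There is a genuine automorphic representation $\otimes\Theta_v$, denoted $\phi\mapsto\theta_\phi$, on which the scalars act trivially, with these properties.

**(T1)** $\Theta_v$ acts on functions on $E_v^\times$, including $C_c^\infty(E_v^\times)$ when $v$ is finite, by
$$\mathbf n(x)\phi(\xi)=\psi_v(x\xi)\phi(\xi),\quad \mathbf h(t)\phi(\xi)=|t|_v(t,\xi)_v\phi(t^2\xi),\quad \mathbf d(t^3)\phi(\xi)=|t|_v^{3/2}\phi(t^3\xi).$$

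**(T2)** The spherical vector is $\tau_v$ outside $S$, and $K_{1/3}(4\pi|\xi|_v^{1/2})$ at complex places.

**(T3)** We have $\theta_\phi(1)=\ell(\phi)+\sum_{\xi\in E^\times}\prod_v\phi_v(\xi)$. The constant term $\ell$ is invariant under $\mathbf n(\mathbb A_E)$ and $\mathbf h(E^\times)$. It satisfies $\ell(\mathbf d(t^3)\phi)=|t|\ell(\phi)$, and hence $\ell(\mathbf h(t^3)\phi)=|t|^2\ell(\phi)$.

For a general $\omega$-algebra we take the product over its factors.

### Other quoted results

**(P)** *Sextic periodicity* [KP; see also BH]. The series in (1) is meromorphic, with at most a simple pole at $7/6$, and $\varrho(\varpi^6r)=\varrho(r)$ for primes $\varpi\nmid6$.

**(E)** *Eisenstein series* [MW, Ch. IV]. $K$-finite Eisenstein series on a finite cover of $\mathrm{SL}_2(\mathbb A_k)$, normalized to converge for $\Re s>1$, are meromorphic and of moderate growth. Their poles in $\Re s>1/2$ are simple. For the trivial cover, the only such pole is $s=1$.

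**(S)** *Subconvexity* [MV]. Over a fixed number field there is $\eta>0$ such that $L(\frac12+it,\chi)\ll(1+|t|)^{O(1)}(N\operatorname{cond}\chi)^{1/4-\eta/2}$ for all finite order $\chi$.

**(O)** *Orders* [DW]. Let $K$ be a cubic étale algebra over a number field $B$, and put $L_K=\zeta_K/\zeta_B$. The generating series of the orders of $K$ over the integers of $B$, counted by index, is
$$\zeta_B(s)\,\zeta_B(3s-1)\,L_K(s)/L_K(2s).$$

## 3. The constant terms of the cubic theta function

A *test function* on $E_S^\times$ is one of the form
$$\phi(\xi)=\phi_f(\xi_f)\prod_{v\mid\infty}K_{1/3}(4\pi|a_v\xi_v|_v^{1/2}),\qquad \phi_f\in C_c^\infty(E_f^\times),\ a_v\ne0.$$
We identify $\phi$ with the global vector $\phi\otimes\tau$. Then $\ell(\phi)=0$, because $\phi_f$ is a sum of vectors $\mathbf n(x)\phi'-\phi'$.

**Lemma 4.** *There is a function $A=A_E$ on the finite group $E_S^\times/E_S^{\times3}$ with the following property. Let $\phi$ be a test function, $x\in E_S$, and $z=a/c$ with $a,c\in O_E$ coprime. Then*
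$$\ell\big(\mathbf w\mathbf n(x)\phi\otimes\mathbf w\mathbf n(z)\tau\big)=\int_{E_S}\phi(\xi)\psi(x\xi)A_z(\xi)|\xi|_E^{-1/6}d\xi, \tag{4}$$
*where*
$$A_z(\xi)=\overline{(a/c)}\,|c|_E^{-2/3}(c,\xi)A(c\xi). \tag{5}$$
*Moreover $A(u\xi)=(\xi,u)A(\xi)$ for $u\in O_E^\times$.*

*Proof.* First let $z=0$, $x=0$ and all $a_v=1$. The left side of (4) is a distribution in $\phi_f$, and
$$\ell(\mathbf w\mathbf d(t^3)\phi)=|t|^{-1}\ell(\mathbf w\phi).$$
The cubes are open and of finite index in $E_f^\times$. So the distribution has the form (4) for a unique $A$. By (T1), (4) then holds for all $x_f$.

Introducing $x_\infty$ multiplies both sides by $\prod_{v\mid\infty}(1+|x_v|_v)^{-2/3}$. On the left this follows from the Iwasawa decomposition and (T3). On the right it is the classical Fourier transform of $|\xi|_v^{-1/6}K_{1/3}(4\pi|\xi|_v^{1/2})$. Applying $\mathbf d(t^3)$ at infinity gives general $a_v$.

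Now let $z$ be general. For $v\mid c$, relation (3) gives
$$\mathbf w\mathbf n(z)\tau_v=(c,a)_v\,\mathbf n(-1/z)\mathbf h(c)\tau_v.$$
For $v\nmid c$ we have $\mathbf w\mathbf n(z)\tau_v=\tau_v=\mathbf h(c)\tau_v$. By the invariance of $\ell$, the left side of (4) equals
$$\overline{(a/c)}\,\ell\big(\mathbf h(c)^{-1}\mathbf w\mathbf n(x)\phi\otimes\tau\big)=\overline{(a/c)}\,\ell\big(\mathbf w\mathbf n(c^2x)\mathbf h(c)\phi\otimes\tau\big).$$
Apply the case $z=0$ and substitute $\xi\mapsto c^{-2}\xi$ to obtain (5). Taking $c$ to be a unit gives the last assertion. ∎

For products, $A_{E_1\times E_2}=A_{E_1}\otimes A_{E_2}$. If $\omega$ is replaced by $\omega^2$ in a field, we use the complex conjugate representation, so $A$ is replaced by $\bar A$.

## 4. Restriction to a subfield

Let $k$ be a number field and $E$ a quadratic étale $k$-algebra with involution $\sigma$. We treat two cases.

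* **Case I:** $k=F$, $E=F[\sqrt r]:=F[X]/(X^2-r)$, and $\delta=\sqrt r$.
* **Case II:** $E=k_\omega:=k\otimes\mathbb Q(\omega)$, and $\delta=(\omega-\omega^2)^3$.

Call $\beta\in O_E$ *admissible* if it is squarefree and coprime to $\beta^\sigma$. Fix such a $\beta$, with $\beta=1$ in Case I. Put $\alpha=\delta\beta^\sigma$, so that $\operatorname{tr}_{E/k}(\alpha\xi)=0$ exactly when $\xi\in\beta k$. Define
$$\mathfrak S(s,\xi)=\sum_{a/c\,\in\, k/O_k}A_{\alpha a/c}(\xi)\,|c|_k^{4/3-2s},$$
with fractions in lowest terms. Below, $\varphi$ is Euler's function.

In Case I, the symbol $(a/c)$ over $E$ is the square of the symbol over $F$. The sum over $a$ therefore vanishes unless the ideal $(c)$ is a cube. Hence
$$\mathfrak S(s,\xi)=A(\xi)\sum_{(d)}\frac{\varphi(d^3)}{|d|_F^{6s}}=A(\xi)\frac{\zeta_F^S(6s-3)}{\zeta_F^S(6s-2)}. \tag{6}$$

In Case II, $\sigma$ inverts all cubic symbols. So a symbol with both entries from $k$ is trivial, after taking the product over the places above any one place of $k$.

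Let $g=\gcd(c,\beta^\sigma)$. The dependence of (5) on $a$ is through $\overline{(a/(c/g))}=(a/g)$, so only $g=1$ contributes. Since $\delta$ is a cube,
$$\mathfrak S(s,\xi)=\sum_{(c)}\varphi(c)|c|_k^{-2s}(\beta/c)(c,\xi)A(c\xi). \tag{7}$$
By (2), this is a finite combination of ratios $L^S(2s-1,\chi)/L^S(2s,\chi)$. It is therefore holomorphic at $2/3$.

Put $j=1$ in Case I and $j=0$ in Case II. For a function $\Omega$ on $k_f^\times/k_f^{\times6}$, let
$$\mathcal D(s,\Omega)=\frac1{[O_k^\times:O_k^{\times6}]}\sum_{0\ne x\in O_k/O_k^{\times6}}\tau(\beta x)\Omega(x)|x|_k^{-s}.$$

**Proposition 5.** *The series $\mathcal D(s,\Omega)$ is meromorphic, and*
$$\lim_{s\to2/3}(s-\tfrac23)^{j+1}\mathcal D(s,\Omega)=\kappa_k|\beta|_E^{-1/6}\lim_{s\to2/3}(s-\tfrac23)^j\ \mathbb E_x\,\Omega(x)\mathfrak S(s,\beta x).$$

*Proof.* We may assume that $\Omega$ is the indicator of the class of some $x_0$. Choose a test function $\phi\ge0$ with $a_v=\alpha_v$, such that $u\mapsto\phi_f(\beta u)$ is nonzero and supported in that class.

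Embed $\mathrm{SL}_2$ over $k$ into $\mathrm{SL}_2$ over $E$ by conjugation $\iota$ with $\mathrm{diag}(\alpha,1)$, and pull back the cover. In Case II, Kubota's cocycle is trivial on each $\mathrm{SL}_2(k_v)$, so the pulled-back cover splits. The splitting agrees with the canonical ones on $\mathrm{SL}_2(k)$ and on almost all $\mathrm{SL}_2(O_v)$, because these groups are perfect.

Put $\Phi(g)=\theta_\phi(\iota g)$ and $f(g)=\ell(\iota(g)\phi)$. Both are right invariant under $K_\infty$ and under a compact open subgroup. Let $H$ be the standard height, with $H(\mathbf h(t))=|t|_k^2$. Then $|f|\ll H^{2/3}$ by (T3). With $\mathcal B$ the upper triangular subgroup, set
$$P(g)=\sum_{\gamma\in\mathcal B(k)\backslash\mathrm{SL}_2(k)}(f\cdot1_{H>1})(\gamma g).$$
High in the cusp, $P=f$, and a theta function minus its constant term decreases rapidly. So $\Phi-P$ is bounded and rapidly decreasing.

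A subscript $N$ will denote the constant term over $k$. For $t\in k^\times\backslash\mathbb A_k^\times$ put $y=|t|_k^6$, and normalize $d^\times t$ so that it pushes forward to $dy/y$. For $\Re s>1$ we compute
$$Z(s)=\int\Phi_N(\mathbf h(t^3))\,y^{s-1}d^\times t$$
in two ways.

*The Fourier expansion.* For $t\in k_S^\times$, (T1) and (T3) give
$$\Phi_N(\mathbf h(t^3))=y\sum_{0\ne x\in O_k}\tau(\beta x)\phi(\beta xt^6).$$
Unfolding the units gives
$$Z(s)=\frac{\mathcal D(s,\Omega)\,m(s)}{\kappa_k\,\mathbb E\Omega},\qquad m(s)=\int_{k_S}\phi(\beta u)|u|_k^{s-1}du. \tag{8}$$
The constant depends only on the measures. To find it, replace $\tau$ by $1$ and $\phi$ by a Schwartz function. At $s=1$, the residue of $Z$ is then $m(1)$ and that of $\mathcal D$ is $\kappa_k\mathbb E\Omega$. Note that $m$ is holomorphic and positive at $2/3$.

*The decomposition $\Phi=(\Phi-P)+P$.* Let $R(s)$ be the contribution of $\Phi-P$. Replacing $\mathbf h(t^3)$ by $\mathbf h(t^3)g$ turns it into a principal series vector of fixed level, spherical at infinity.

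Such vectors form a finite-dimensional space. So their value at $g=1$ is their pairing with a fixed $K$-finite section. By unfolding, $R(s)$ is the integral of $\Phi-P$ against an Eisenstein series. By (E), $R$ is meromorphic with a pole of order at most $j$ at $2/3$.

For $P$, note that $f(\mathbf h(t^3))=0$. The Bruhat decomposition gives
$$P_N(\mathbf h(t^3))=y^{1/3}\int_{\mathbb A_k}f(\mathbf w\mathbf n(x))\,1_{H(\mathbf w\mathbf n(x))>y}\,dx.$$
Since $\iota(\mathbf w)=\mathbf h(\alpha)\mathbf w$, we obtain
$$Z(s)=R(s)+\frac{M(s)}{s-2/3},\qquad M(s)=\int_{\mathbb A_k}\ell(\mathbf w\mathbf n(\alpha x)\phi)\,H(\mathbf w\mathbf n(x))^{s-2/3}dx. \tag{9}$$

Modulo integral adeles, the part of $x$ outside $S$ is a fraction $a/c\in k/O_k$. It contributes $|c|_k^{-2}$ to the height. Hence Lemma 4 gives
$$M(s)=\sum_{\mathcal C\in E_S^\times/E_S^{\times3}}\mathfrak S(s,\mathcal C)I_{\mathcal C}(s),$$
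where
$$I_{\mathcal C}(s)=\int_{k_S}H(\mathbf w\mathbf n(x))^{s-2/3}\int_{\mathcal C}\phi(\xi)\psi(\alpha x\xi)|\xi|_E^{-1/6}d\xi\,dx .$$
The inner integral has compact support in $x_f$. It is $O((1+|x_v|_v)^{-4/3})$ at each infinite place of $k$. So $I_{\mathcal C}$ is holomorphic near $2/3$.

Complete $\beta$ to an $O_k$-basis $\beta,\beta'$ of $O_E$. Then $\operatorname{tr}(\alpha\beta)=0$ and $\operatorname{tr}(\alpha\beta')$ is a unit. Fourier inversion in the $\beta'$-coordinate gives
$$I_{\mathcal C}(\tfrac23)=|\beta|_E^{-1/6}\int_{\beta u\in\mathcal C}\phi(\beta u)|u|_k^{-1/3}du.$$
This is $|\beta|_E^{-1/6}m(\frac23)$ if $\beta x_0\in\mathcal C$, and $0$ otherwise. Multiply (8) and (9) by $(s-\frac23)^{j+1}$ and let $s\to\frac23$. ∎

## 5. Case I: the sextic coefficients

Let $U\subset F_f^\times$ be the group of integral units congruent to $1$ modulo $3$. Then
$$F_S^\times=O_F^\times\times\mathbb C^\times\times U.$$
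The Hilbert symbol is trivial on $U\times U$ by cubic reciprocity, and on $O_F^\times\times O_F^\times$ by (2). It therefore pairs $U/U^3$ perfectly with $O_F^\times/O_F^{\times3}$. Define
$$J(r)=\mathbb E_{c\in U}\,(c,r)_F\,A_{F[\sqrt r]}(c),$$
where the subscript indicates the algebra in which the symbol is taken.

**Proposition 6.** $\displaystyle\varrho(16r)=\frac{\pi}{10\sqrt3\,\zeta_F(2)}\,J(r)$.

*Proof.* Let $c\in O_F$ be squarefree. By the Hasse–Davenport lifting relation, a prime $\mathfrak p\mid c$ contributes $\tau_{\mathfrak p}(c)^2$ to $G_E(c)$ if it splits in $E$. If it is inert, it contributes $-\tau_{\mathfrak p}(c)^2$. Thus
$$G_E(c)=(r/c)_2\,G_F(c)^2 .$$

The duplication formula for Gauss sums is $g(\chi)g(\chi\chi_2)=\bar\chi(4)g(\chi^2)g(\chi_2)$, where $\chi_2$ is quadratic. Apply it with $\chi$ the sextic symbol. For primary squarefree $c$ prime to $S$ it gives
$$\frac{\overline{\varepsilon(c)}\,g_6(16r,c)}{\sqrt{Nc}}=\overline{(r/c)_6}\;G(c)^2=(c,r)_F\,G_E(c). \tag{10}$$
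The left side vanishes if $c$ is prime to $S$ and not squarefree.

Let $\Omega$ be invariant under cubes, supported on $UF_f^{\times3}$, and equal to $[O_F^\times:O_F^{\times3}]\,(c,r)_F$ on $U$. Then $\mathcal D(s,\Omega)$ is $\zeta_F^S(3s-1)$ times the Dirichlet series with coefficients (10). By Proposition 5 and (6), the residue of that series at $2/3$ is
$$\frac{3}{\kappa_F}\cdot\frac{\kappa_F^2\,J(r)}{6\zeta_F^S(2)}=\frac{\pi J(r)}{6\sqrt3\,\zeta_F(2)}\prod_{\mathfrak p\text{ above }S}\Big(1+\frac1{N\mathfrak p}\Big)^{-1}. \tag{11}$$

It remains to restore the primes above $S$ that do not divide $6$. Let $\mathcal K_{\mathcal P}(r,s)$ be the series in (1), restricted to $c$ coprime to a finite set of primes $\mathcal P$. Let $\varpi\notin\mathcal P$ be an odd primary prime of norm $q$. Directly from the definition:

* $g_6(\varpi^6r,c)=g_6(r,c)$ if $\varpi\nmid c$;
* $g_6(\varpi^6r,c)=0$ if $1\le v_\varpi(c)\le5$;
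* $g_6(\varpi^6r,\varpi^6c)=(q^6-q^51_{\varpi\nmid c})\,g_6(r,c)$.

Therefore
$$\mathcal K_{\mathcal P}(\varpi^6r,s)-q^{6-6s}\mathcal K_{\mathcal P}(r,s)=(1-q^{5-6s})\,\mathcal K_{\mathcal P\cup\{\varpi\}}(r,s).$$
By (P) and induction, adding $\varpi$ to $\mathcal P$ divides the residue at $7/6$ by $1+1/q$, for every $r$. These factors cancel those in (11). The two primes dividing $6$ leave the factor $\frac34\cdot\frac45$. ∎

## 6. Case II: evaluation of the constant term

For a character $\nu$ of $k_S^\times$ with $\nu^3=1$, let $\gamma(\nu)$ be the product over the places above $S$ of Tate's factors
$$\gamma(\tfrac13,\nu_v,\psi_v)=\epsilon(\tfrac13,\nu_v,\psi_v)\,L(\tfrac23,\bar\nu_v)/L(\tfrac13,\nu_v).$$
It is finite and nonzero.

**Proposition 7.** *Let $k$ be a product of $e$ number fields, and let $E=k_\omega$. For $\xi\in E_S^\times$,*
$$A_E(\xi)=3^{-e}\,(\xi,\xi^\sigma)\sum_\nu\frac{\nu(\xi\xi^\sigma)}{\gamma(\nu)}.$$
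*The sum is over the characters $\nu$ of $k_S^\times/k_S^{\times3}$ with $\nu(u)=(\xi,u)$ for all $u\in O_k^\times$.*

*Proof.* We may assume that $k$ is a field. For any character $\nu$ of $k_S^\times/k_S^{\times 3}$ put
$$a(\nu)=\mathbb E_x\,\nu(x)(\xi,x)A(\xi x).$$
Then $A(\xi)=\sum_\nu a(\nu)$. By the last part of Lemma 4, $a(\nu)=0$ unless $\nu$ satisfies the stated condition. Fix such a $\nu$.

For admissible $\beta\in\xi E_S^{\times3}$ define
$$\chi(c)=\chi_\beta(c)=(c/\beta)\bar\nu(c).$$
By (2) this is trivial on $O_k^\times$. It is a Hecke character of $k$ with component $\nu$ above $S$ and conductor $n=\beta\beta^\sigma$ outside $S$. By Lemma 8 below, we can choose $\beta$ with $L^S(\frac13,\chi)\ne0$.

Apply Proposition 5 with $\Omega(x)=(\beta,x)\nu(x)$. By (7) and (2),
$$\mathbb E_x\,\Omega(x)\mathfrak S(s,\beta x)=a(\nu)\frac{L^S(2s-1,\chi)}{L^S(2s,\chi)}.$$

To compute $\mathcal D$, note that $G_E(c)=1$ for squarefree $c\in O_k$. At a split prime the two local Gauss sums are complex conjugates. At an inert prime the symbol is trivial on the residue field of $k$, and summing along lines gives the value $1$.

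For cubefree $c\in O_k$, the coefficient $\tau(\beta c)$ vanishes unless $c$ is squarefree and prime to $\beta$. In that case (2) gives $\tau(\beta c)\Omega(c)=G_E(\beta)\bar\chi(c)$. Hence
$$\mathcal D(s,\Omega)=G_E(\beta)\,\zeta_k^S(3s-1)\frac{L^S(s,\bar\chi)}{L^S(2s,\chi)}.$$
Proposition 5 now says
$$a(\nu)\,L^S(\tfrac13,\chi)=\tfrac13|\beta|_E^{1/6}G_E(\beta)\,L^S(\tfrac23,\bar\chi). \tag{12}$$

The functional equation is $L^S(\frac13,\chi)=\gamma(\nu)\,\epsilon_n\,L^S(\frac23,\bar\chi)$, where $\epsilon_n$ is the product of the local constants at the primes dividing $n$. The product of the local components of $\chi$ at these primes is $\overline{(\cdot/\beta)}$ on units, and takes the value $\bar\nu(n)$ at $n$. Tate's formula gives
$$\epsilon_n=|\beta|_E^{-1/3}\,\bar\nu(n)\sum_{x\bmod n}(x/\beta)\prod_{\mathfrak p\mid n}\psi_{\mathfrak p}(x/n)=|\beta|_E^{1/6}\,\bar\nu(n)\,(\beta^\sigma/\beta)\,G_E(\beta).$$
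The last step uses $E_v=k_{\mathfrak p}$ for $v\mid\beta$, and $1/\beta=\beta^\sigma/n$.

Finally, $(\beta/\beta^\sigma)=\overline{(\beta^\sigma/\beta)}$, so (2) gives $\overline{(\beta^\sigma/\beta)}=(\beta,\beta^\sigma)$. Dividing in (12) yields
$$a(\nu)=\tfrac13(\beta,\beta^\sigma)\,\nu(\beta\beta^\sigma)/\gamma(\nu).$$
This depends only on the class of $\beta$, which is that of $\xi$. ∎

**Lemma 8.** *There is an admissible $\beta\in\xi E_S^{\times3}$ with $L^S(\frac13,\chi_\beta)\ne0$.*

*Proof.* By the functional equation it suffices to treat the point $\frac23$. The character $\chi_\beta$ depends only on the ideal $(\beta)$. The condition on this ideal is detected by the finitely many Hecke characters of $E_S^\times/O_E^\times E_S^{\times3}$.

We sum over such ideals with a fixed smooth weight $w(|\beta|/Q)\ge0$, supported on $|\beta|\asymp Q$, and let $Q\to\infty$. Take a smooth cutoff $V\ge0$ equal to $1$ near $0$. The approximate functional equation is
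$$L^S(\tfrac23,\chi_\beta)=\sum_{(b)}\frac{\chi_\beta(b)}{|b|^{2/3}}V\Big(\frac{|b|}Y\Big)+\frac{W_\beta}{|\beta|^{1/6}}\sum_{(b)}\frac{\bar\chi_\beta(b)}{|b|^{1/3}}V^*\Big(\frac{|b|Y}{|\beta|}\Big).$$
Here $|b|=|b|_k$ and $|W_\beta|=1$. The function $V^*$ is a rapidly decreasing Mellin integral depending only on $V$ and $\nu$.

*The first sum.* Cube ideals $(b)$ contribute nonnegatively, and $b=1$ contributes $\gg Q$.

If $(b)$ is not a cube, then $(b/\cdot)$ is a Hecke character of $E$ of conductor $O(|b|^2)$. It is ramified outside $S$ on every factor of $E$. The generating series over admissible $\beta$ is a finite sum of Hecke $L$-functions, each times an Euler product that converges absolutely to the right of $\frac12$. By (S), the sum over $\beta$ is $O(Q^{1/2+\epsilon}|b|^{1/2-\eta+\epsilon})$. So the non-cubes contribute
$$O(Q^{1/2+\epsilon}Y^{5/6-\eta+\epsilon}).$$

*The second sum.* Separate the variables in $V^*$, and split into ranges $|b|\asymp X\le Q^{1+\epsilon}/Y$. For bounded coefficients $c_b$ we have
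$$\sum_{|\beta|\asymp Q}\Big|\sum_{|b|\asymp X}c_b\,(b/\beta)\Big|^2\ll Q^\epsilon(QX+X^4).$$
To see this, extend the sum smoothly to all ideals and open the square. There are $O(X)$ pairs for which $(b_1/b_2)$ is the cube of a fractional ideal, and each contributes $O(Q^{1+\epsilon})$. Every other pair gives a nontrivial character of conductor $O(X^4)$. Its smooth sum is $O(Q^\epsilon X^2)$ by the functional equation.

By Cauchy–Schwarz, each range contributes
$$O\big(Q^\epsilon(Q^{5/6}X^{1/6}+Q^{1/3}X^{5/3})\big).$$
With $Y=Q^{3/5+\eta/2}$, all error terms are $o(Q)$. The average is therefore nonzero. ∎

## 7. Proofs of the theorems

Put $g_0=(2\pi)^{-1/3}\Gamma(\frac13)$. The infinite places contribute
$$\Gamma_k=3^{(r_1+r_2)/2}\,g_0^{[k:\mathbb Q]}$$
to $\gamma(\nu)^{-1}$, where $(r_1,r_2)$ is the signature of $k$.

Let $\chi$ be a Hecke character of $k$ with $\chi^3=1$, unramified outside $S$. Write $\chi_S$ for its component above $S$, $W(\chi)$ for its root number, and $\mathfrak c$ for its conductor times the different of $k$. Let $\lambda$ be an unramified character of $k_S^\times$ with $\lambda^3=1$.

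At an unramified place, $L(\frac13,\nu_v)/L(\frac23,\bar\nu_v)=1+\nu_v(\varpi)q^{-1/3}$. The rule for unramified twists of local constants therefore gives
$$\frac1{\gamma(\chi_S\lambda)}=\frac{\Gamma_k}{W(\chi)}\sum_{\mathfrak a}\chi(\mathfrak a)\,\bar\lambda(\mathfrak c\mathfrak a^2)\,N(\mathfrak c\mathfrak a^2)^{-1/6}. \tag{13}$$
Here $\mathfrak a$ runs over the squarefree integral ideals supported above $S$.

### Theorems 1 and 2

We prove both at once, with the following data.

| | $B$ | $\Delta$ | $y$ | $\mathcal V\subset (B_\omega)_f^\times$ |
|---|---|---|---|---|
| Theorem 1 | $\mathbb Q$ | $D$ | $D$ | $U$ |
| Theorem 2 | $F$ | $\Delta$ | $-3\Delta$ | $\{(c_1,c_2)\in U^2:(c_1/c_2,\omega)_F=1\}$ |

Let $k=B[\sqrt\Delta]$. In both cases $(y)=\mathfrak D_B^2\,(\Delta)$, where $\mathfrak D_B$ is the different. Put
$$\mathcal J=\mathbb E_{c\in\mathcal V}\,(c,y)_{B_\omega}A_{k_\omega}(c).$$

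For Theorem 1, $\mathcal J=J(D)$.

For Theorem 2 we have $k_\omega=k\times k$, with conjugate $\omega$-structures on the factors. So $A_{k_\omega}(c_1,c_2)=A_k(c_1)\overline{A_k(c_2)}$. The algebra $F[\sqrt{\omega^iy}]$ is $k$ for every $i$, and summing over $i$ detects the index-three subgroup $\mathcal V$ of $U^2$. Hence $\mathcal J=\sum_i|J(\omega^iy)|^2$.

For $c\in\mathcal V$, the symbol $(c,c^\sigma)$ is trivial and the character $\lambda_c=(c,\cdot)_{B_\omega}$ of $B_S^\times$ is unramified. This follows from the triviality of the symbol on $U\times U$ and the definition of $\mathcal V$.

By the perfect pairing of §5, $\lambda_c$ runs over all unramified cubic characters. The elements with $c^\sigma=c$ have $\lambda_c=1$, and they realize every class of $cc^\sigma$ modulo cubes. So $\lambda_c$ and the class of $cc^\sigma$ vary independently.

In Proposition 7, the characters that occur are
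$$\nu=\chi_S\cdot(\lambda_c\circ N_{k/B}),$$
where $\chi$ runs over the Hecke characters of $k$ with $\chi^3=1$ that are unramified outside $S$. For these, $\nu(cc^\sigma)=\chi_S(cc^\sigma)$.

Modulo cubes, $B_S^\times$ is generated by $O_B^\times$ and the elements $cc^\sigma$. Averaging over $cc^\sigma$ therefore retains exactly those $\chi$ that are trivial on the ideles of $B$.

By class field theory, these characters correspond to the cubic étale $B$-algebras $K$ with discriminant algebra $k$. Under this correspondence,
$$L(s,\chi)=L_K(s),\qquad W(\chi)=1,\qquad N_{k/B}\mathfrak c=\mathfrak D_B^2\,\mathfrak d_K,$$
where $\mathfrak d$ denotes the discriminant over $B$. The trivial character corresponds to $B\times k$, and each pair $\chi\ne\bar\chi$ to a cubic field. The automorphism groups have orders $2$ and $1$ if $k$ is a field, and $6$ and $3$ if it is not. In both cases,
$$3^{-e}\sum_\chi=\frac23\sum_K\frac1{|\mathrm{Aut}\,K|}.$$

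Write $L_K(s)/L_K(2s)=\sum_{\mathfrak f}b_K(\mathfrak f)N\mathfrak f^{-s}$. Then $b_K(\mathfrak f)$ is the sum of $\chi(\mathfrak a)$ over the squarefree $\mathfrak a$ of relative norm $\mathfrak f$. Insert (13) and average over $\lambda_c$ to obtain
$$\mathcal J=\frac23\Gamma_k\,N(y)^{-1/6}\sum_{\mathfrak d_K\mathfrak f^2\mathfrak e^6=(\Delta)}\frac{b_K(\mathfrak f)\,N\mathfrak e}{|\mathrm{Aut}\,K|}. \tag{14}$$
Indeed, the average forces $(\Delta)/\mathfrak d_K\mathfrak f^2$ to be a cube, and this ideal is already a square. Here $N$ is the ideal norm from $B$, and $\mathfrak e$ is a priori fractional.

In every nonzero term $\mathfrak e$ is integral. To see this, write $(\Delta)=\mathfrak d_k\mathfrak g_0^2$ and $\mathfrak d_K\mathfrak f^2=\mathfrak d_k\mathfrak g^2$. Then $\mathfrak g_0$ is integral and $\mathfrak e^3=\mathfrak g_0/\mathfrak g$. There are two cases at a prime $\mathfrak p$.

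* If $\mathfrak p$ is not totally ramified in $K$, then $v_{\mathfrak p}(\mathfrak g)=v_{\mathfrak p}(\mathfrak f)\le2$.
* If it is totally ramified, then $v_{\mathfrak p}(\mathfrak f)=0$ and $v_{\mathfrak p}(\mathfrak d_K)\le2+3v_{\mathfrak p}(3)$.

So $v_{\mathfrak p}(\mathfrak g)\le2$, except at $\mathfrak p=(\sqrt{-3})$ when $B=F$. There $v_{\mathfrak p}(\mathfrak g)\le4$, while $27\mid\Delta$ gives $v_{\mathfrak p}(\mathfrak g_0)\ge3$. Thus $3v_{\mathfrak p}(\mathfrak e)\ge-2$ everywhere, as claimed.

The restrictions on ramification and support outside $S$ are now automatic. By (O), the sum in (14) is $h^*(\Delta)$ over $B$. Hence
$$\mathcal J=\tfrac23\,\Gamma_k\,N(y)^{-1/6}\,h^*_B(\Delta).$$

For $B=\mathbb Q$ we have $\Gamma_k=3g_0^2$ if $D>0$, and $\Gamma_k=\sqrt3\,g_0^2$ if $D<0$. Since $h^*(1)=\frac16$, we get $J(1)=g_0^2/3$. Proposition 6 now gives Theorem 1.

For $B=F$ we have $\Gamma_k=3g_0^4$, so $\frac23\Gamma_k/J(1)^2=18$. This gives Theorem 2. ∎

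### Theorem 3

Apply Proposition 7 and (13) with $k=\mathbb Q$, $c\in U$ and $\lambda=(c,\cdot)_F$. The terms are indexed by a Dirichlet character $\chi$ with $\chi^3=1$ and a squarefree integer $d$ prime to its conductor.

First suppose that the conductor and $d$ are prime to $3$. Then $\chi=(\cdot/\pi)$ for a unique primary squarefree $\pi$ with no rational prime factor, and $W(\chi)=G(\pi)$. Cubic reciprocity gives
$$\chi_S(c\bar c)\,\bar\lambda(\pi\bar\pi d^2)=(c,\pi d)_F,\qquad \chi(d)\,\overline{G(\pi)}=\overline{G(\pi d)},$$
where the sign of $d$ is chosen to make it primary. The product $n=\pi d$ runs once over the primary squarefree elements supported above $S$.

In the remaining terms, exactly one of the conductor and $d$ is divisible by $3$, so $9$ exactly divides $\mathfrak c\mathfrak a^2$. Such a term is a multiple of a character $(c,3\omega^in)_F$ with $n$ primary. Thus
$$A_F(c)=\frac{g_0}{\sqrt3}\Big(\sum_n\frac{\overline{G(n)}}{Nn^{1/6}}\,(c,n)_F+\sum_{i,n}a_{i,n}\,(c,3\omega^in)_F\Big)$$
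for some constants $a_{i,n}$.

Now $J(m^2)=\mathbb E_{c\in U}(c,m^2)_F\,A_F(c)^2$. Expand the square. By the perfect pairing of §5, a product of two terms survives exactly when their indices multiply to $m$ times a cube. Since $m$ is prime to $3$, the second sum never contributes. We obtain
$$T(m^2)=Nm^{1/6}\,\frac{J(m^2)}{J(1)}=\sum_{n_1n_2d^3=m}\overline{G(n_1)G(n_2)}\;Nd^{1/2},$$
which is Theorem 3. ∎

### Two consistency checks

1. Trivially $T(-27D)=\sqrt3\,T(D)$. So Theorem 1 gives $h^*(-27D)=3h^*(D)$ for $D>0$, and $h^*(-27D)=h^*(D)$ for $D<0$. This is a reflection identity of Ohno–Nakagawa type. For example, $h^*(-23)=h^*(621)=\frac32$.

2. For a prime $p\equiv1\pmod3$, Theorem 3 gives $T(p^2)=4$. Theorem 1 gives $6(\frac26+\frac13)=4$, where the $\frac13$ comes from the cyclic cubic field of conductor $p$.

## References

[As] T. Asai, *On certain Dirichlet series associated with Hilbert modular forms and Rankin's method*, Math. Ann. 226 (1977).

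[BH] R. Bröker, J. Hoffstein, *Fourier coefficients of sextic theta series*, arXiv:1312.0568.

[CFH] G. Chinta, S. Friedberg, J. Hoffstein, *Double Dirichlet series and theta functions*, in Contributions in Analytic and Algebraic Number Theory, Springer, 2012.

[De] P. Deligne, *Sommes de Gauss cubiques et revêtements de SL(2), d'après S. J. Patterson*, Séminaire Bourbaki, exposé 539.

[DW] B. Datskovsky, D. Wright, *The adelic zeta function associated to the space of binary cubic forms II*, J. Reine Angew. Math. 367 (1986).

[FDH] A. de Faveri, A. Dunn, J. Hoffstein, *Non-orthogonality of the cubic and quartic large sieves via Rankin–Selberg*, arXiv:2607.07911.

[FG] S. Friedberg, D. Ginzburg, *Descent and theta functions for metaplectic groups*, arXiv:1403.3930.

[HL1] R. Hough, E. H. Lee, *Subconvexity of Shintani's zeta function*, arXiv:2104.13558.

[HL2] R. Hough, E. H. Lee, *Subconvexity of twisted Shintani zeta functions*, arXiv:2206.00880.

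[KP] D. Kazhdan, S. J. Patterson, *Metaplectic forms*, Publ. Math. IHÉS 59 (1984).

[MV] P. Michel, A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).

[MW] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge, 1995.

[Na] J. Nakagawa, *On the relations among the class numbers of binary cubic forms*, Invent. Math. 134 (1998).

[Pa] S. J. Patterson, *A cubic analogue of the theta series I, II*, J. Reine Angew. Math. 296 (1977).

[Sh] T. Shintani, *On Dirichlet series whose coefficients are class numbers of integral binary cubic forms*, J. Math. Soc. Japan 24 (1972).

[Th] F. Thorne, *Shintani's zeta function is not a finite sum of Euler products*, arXiv:1112.1397.

[Za] D. Zagier, *The Rankin–Selberg method for automorphic functions which are not of rapid decay*, J. Fac. Sci. Univ. Tokyo 28 (1981).
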